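\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\wtilde}{\widetilde}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\nklt}{nklt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Real}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title[Extension of forms by integration by parts]{Differential forms on log
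canonical complex spaces -- Extension by integration by parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We give a short proof of the extension theorem of Greb, Kebekus and Peternell
  for holomorphic forms on log canonical pairs, without assuming local
  algebraicity. A single application of Stokes' theorem on a resolution of
  singularities reduces the extension of $p$-forms to that of $(p+1)$-forms, and
  in top degree the theorem follows from the definition of the singularities.
  Hodge theory, vanishing theorems and the minimal model program are not used.

  As an application, we reprove the vanishing of reflexive pluri-forms on
  factorial, rationally connected varieties with canonical singularities,
  without slope stability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A holomorphic form on the smooth part of a normal complex space may acquire
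poles when it is pulled back to a resolution. On the singular spaces of minimal
model theory, these poles are absent or at worst logarithmic. This is what makes
it possible to work with differential forms on such spaces much as one does on
manifolds. The simplest version of the statement reads as follows.

\begin{thm}[Extension on klt spaces, cf.~Theorem~\ref{thm:main}]\label{thm:klt}
  Let $(X,D)$ be a klt pair, where $X$ is a normal complex space and $D$ an
  effective $\bQ$-divisor, and let $\pi\colon\wtilde X\to X$ be a log
  resolution. Then $\pi_*\Omega^p_{\wtilde X}$ is reflexive for every $p$.
\end{thm}

Greb, Kebekus and Peternell proved this result, and a logarithmic version for
log canonical pairs, when $(X,D)$ is locally algebraic \cite[Thms.~1.2
and~2.12]{GKP14}. The purpose of this paper is to give an elementary proof of
their theorem in its general, log canonical form.

The argument in \cite{GKP14} is a reduction, by GAGA, to the algebraic theorem
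of Greb, Kebekus, Kov\'acs and Peternell \cite[Thm.~1.5]{GKKP11}. The difficulty
lies in that theorem, whose long proof uses the minimal model program and
vanishing theorems of Hodge-theoretic origin. Kebekus and Schnell \cite{KS21}
later found an extension criterion on arbitrary reduced complex spaces, which
implies Theorem~\ref{thm:klt} as stated. They use the Decomposition Theorem and
Saito's mixed Hodge modules, and they ask for an analytic proof. Park's proof of
the log canonical case for algebraic varieties \cite{Par23} also rests on mixed
Hodge modules. For forms whose degree is small compared with the codimension of
the singular locus, extension goes back to \cite{vSS85, Fle88}, and Graf
\cite{Gra19} has a simpler argument in that range if logarithmic poles are
allowed.

None of these results is used below. Beyond the basic theory of complex spaces,
our proof of the extension theorem needs only resolution of singularities.

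\subsection*{Outline of the paper}

\subsubsection*{The extension theorem}

Section~\ref{sec:ext} contains the complete proof. Locally over $X\subset\bC^N$,
a suitable resolution carries a K\"ahler form $i\partial\bar\partial\varphi$
whose potential $\varphi$ has logarithmic poles along a divisor $E$ containing
the exceptional set. Let $\alpha$ be a holomorphic form of degree $p<\dim X$,
defined off $E$. Integration by parts bounds a weighted $L^2$-norm of $\alpha$
by weighted $L^2$-norms of the $(p+1)$-forms $d\alpha$ and $dz_j\wedge\alpha$.
The term caused by cutting off near $E$ has a favourable sign, so nothing needs
to be known beforehand about the growth of $\alpha$. Descending induction on $p$
then gives holomorphic extension with the weight $1+e^\varphi$, and logarithmic
extension with the weight $e^\varphi$.

The idea of testing $\alpha$ by means of $d\alpha$ and $dz_j\wedge\alpha$ is due
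to Kebekus and Schnell, whose criterion we recover in Remark~\ref{rem:KS}. The
estimate is a Hardy-type inequality, akin to that of Donnelly and Fefferman
\cite{DF83}. Ohsawa has applied $L^2$-methods to isolated singularities, see
\cite{Ohs97}. Related integrations by parts appear in Sibony's work on the
extension of positive currents \cite{Sib85} and in Demailly's work on
holomorphic $p$-forms \cite{Dem02}. What seems to be new is that one such
inequality proves the entire extension theorem.

\subsubsection*{Pluri-forms on rationally connected varieties}

Section~\ref{sec:rc} treats a second theorem of \cite{GKP14}: a factorial,
rationally chain connected variety with canonical singularities has no reflexive
pluri-forms. The original proof combines the extension theorem with the tensor
product theorem for sheaves that are semistable with respect to a movable class.
We replace the latter by an argument from invariant theory, which goes back to
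Bogomolov \cite{Bog78} and Ramanan--Ramanathan \cite{RR84} and is given in
Appendix~\ref{sec:app}. Section~\ref{sec:ext} does not depend on this material.

\section{Holomorphic forms on log canonical pairs}\label{sec:ext}

Throughout this section, complex spaces are reduced and of pure dimension $n$.
Resolutions are proper, but need not be projective.

\subsection{Log canonical pairs and logarithmic forms}

\begin{defn}[Log canonical and klt pairs]\label{def:lc}
  Let $X$ be a normal complex space and $D$ an effective $\bQ$-divisor. The pair
  $(X,D)$ is \emph{log canonical} if $X$ is covered by open sets $U$ with the
  following property. For some $m>0$, the divisor $mD|_U$ is integral, the sheaf
  $\sO_U(m(K_X+D))$ is generated by a single $m$-canonical form $\tau$, and
  \begin{equation}\label{eq:lc}
    \ord_F(r^*\tau)\geq -m
  \end{equation}
  for every resolution $r\colon Y\to U$ and every prime divisor $F\subset Y$. The
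  pair is \emph{klt} if these inequalities are strict. The points that have no
  klt neighbourhood form an analytic subset, denoted by $\nklt(X,D)$.
\end{defn}

The number $\frac1m\ord_F(r^*\tau)$ is the discrepancy of $F$, so these are the
usual notions, cf.~\cite[Sect.~2.3]{KM98} and \cite[Sect.~2.1]{GKP14}.

\begin{rem}[Forms with poles along a divisor]\label{rem:forms}
  Let $E$ be a reduced simple normal crossing (snc) divisor on a manifold $Y$,
  with local equation $h=y_1\cdots y_s$, and let $\alpha$ be a holomorphic form
  on $Y\setminus E$. We use three textbook facts; see \cite[\S2]{EV92} for
  logarithmic forms.
  \begin{enumerate}
  \item\label{it:L2} If the coefficients of $\alpha$ are locally square
    integrable on $Y$, then $\alpha$ extends holomorphically to $Y$, as one sees
    from their Laurent expansions.
  \item\label{it:log} The form $\alpha$ is \emph{logarithmic} if and only if
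    $h\alpha$ and $h\,d\alpha$ extend holomorphically. Logarithmic forms are
    stable under $d$ and under wedge products. They form locally free sheaves
    $\Omega^p_Y(\log E)$, and hence extend across analytic sets of codimension
    at least two.
  \item\label{it:pull} If $g\colon Y'\to Y$ is a holomorphic map of manifolds
    such that $g^{-1}(E)$ is an snc divisor, then logarithmic forms pull back to
    logarithmic forms.
  \end{enumerate}
\end{rem}

\subsection{The extension theorem}

The following is \cite[Thm.~2.12]{GKP14}, with the hypothesis of local
algebraicity removed. It contains Theorem~\ref{thm:klt} as the case
$\nklt(X,D)=\emptyset$.

\begin{thm}[Extension on log canonical pairs]\label{thm:main}
  Let $(X,D)$ be a log canonical pair and $\pi\colon\wtilde X\to X$ a log
  resolution of $(X,D)$. Let $\wtilde D$ be the sum of all prime divisors
  contained in $\pi^{-1}(\nklt(X,D))$. Then $\pi_*\Omega^p_{\wtilde X}(\log
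  \wtilde D)$ is reflexive for $0\leq p\leq n$.
\end{thm}

\subsection{Proof of Theorem~\ref*{thm:main}}

The proof uses three lemmas. The first is the estimate on which everything
rests.

\begin{lem}[Hardy-type inequality]\label{lem:hardy}
  Let $M$ be a complex manifold of dimension $n$, and let $\varphi,\rho\colon
  M\to\bR$ be smooth functions. Assume that $\omega:=i\partial\bar\partial
  \varphi$ is a K\"ahler form and that $\supp\rho\cap\{\varphi\geq t\}$ is
  compact for every $t\in\bR$. Let $\chi\colon\bR\to\bR$ be smooth, with
  $\chi>0$ and $\chi'>0$. Then every holomorphic $p$-form $\alpha$ on $M$ with
  $p<n$ satisfies
  \begin{equation}\label{eq:hardy}
    (n-p)\int_M\chi(\varphi)\,\rho^2|\alpha|^2\,dV\;\leq\;
    \int_M\frac{\chi(\varphi)^2}{\chi'(\varphi)}\,|\eta|^2\,dV,
  \end{equation}
  where $\eta:=\partial\rho\wedge\alpha+\frac12\rho\,d\alpha$. Norms and volume
  are those of $\omega$, and the integrals may be infinite.
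\end{lem}

\begin{proof}
  Put $\omega_q:=\omega^q/q!$ and $dV:=\omega_n$. The Hermitian product of two
  $(q,0)$-forms is given by $\langle u,u'\rangle\,dV=i^{q^2}u\wedge\overline{u'}
  \wedge\omega_{n-q}$. Set $v:=\partial\varphi\wedge\alpha$. Since $\alpha$ is
  holomorphic, we have $\partial\bar v=-i\,\omega\wedge\bar\alpha$. For any
  smooth function $g$, it follows that
  \begin{multline}\label{eq:stokes}
    d\bigl(i^{(p+1)^2}g\,\alpha\wedge\bar v\wedge\omega_{n-p-1}\bigr)\\
    =\bigl(\langle\partial g\wedge\alpha+g\,d\alpha,\,v\rangle
    +(n-p)\,g\,|\alpha|^2\bigr)\,dV.
  \end{multline}
  Here we have used that $d=\partial$ on forms of type $(n-1,n)$, that
  $\omega\wedge\omega_{n-p-1}=(n-p)\,\omega_{n-p}$, and that
  $i^{(p+1)^2}(-1)^p(-i)=i^{p^2}$.

  Choose a smooth non-decreasing function $\kappa\colon\bR\to[0,1]$ that equals
  $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For an integer $k$, abbreviate
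  $\kappa(\varphi+k)$ and $\kappa'(\varphi+k)$ to $\kappa_k$ and $\kappa'_k$, and
  write $\chi,\chi'$ for $\chi(\varphi),\chi'(\varphi)$. The function
  $g:=\kappa_k\chi\rho^2$ has compact support, and
  \begin{align*}
    \Real\langle\partial g\wedge\alpha+g\,d\alpha,\,v\rangle
    &=\underbrace{\kappa'_k\chi\rho^2|v|^2}_{\geq0}
    +\kappa_k\bigl(\chi'\rho^2|v|^2+2\chi\rho\Real\langle\eta,v\rangle\bigr)\\
    &\geq-\kappa_k\frac{\chi^2}{\chi'}|\eta|^2,
  \end{align*}
  by completing the square. By Stokes' theorem, the integral of
  \eqref{eq:stokes} is zero. Hence
  \[
    (n-p)\int_M\kappa_k\,\chi\rho^2|\alpha|^2\,dV\leq
    \int_M\kappa_k\,\frac{\chi^2}{\chi'}|\eta|^2\,dV.
  \]
  Now let $k\to\infty$ and use monotone convergence.
\end{proof}

The second lemma is a standard construction that provides the potential
$\varphi$.

\begin{lem}[A resolution with a K\"ahler potential]\label{lem:model}
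  Let $X$ be a complex space and $Z\subset X$ a nowhere dense analytic subset
  containing the singular locus. Every point of $X$ has arbitrarily small
  neighbourhoods $U$, embedded as closed subspaces of a ball $B\subset\bC^N$,
  for which there exist
  \begin{enumerate}
  \item a resolution $r\colon Y\to U$, biholomorphic over $U\setminus Z$, such
    that $E:=r^{-1}(Z)$ is an snc divisor, and
  \item a K\"ahler form $\omega$ on $Y$ and a smooth real function $\varphi$ on
    $Y\setminus E$ with $i\partial\bar\partial\varphi=\omega$,
  \end{enumerate}
  such that in local coordinates with $E=\{y_1\cdots y_s=0\}$, we have
  \begin{equation}\label{eq:phi}
    \varphi=\sum_{j=1}^s a_j\log|y_j|^2+(\text{smooth function}),\qquad 0<a_j<1.
  \end{equation}
\end{lem}

\begin{proof}
  We shrink $B$ and $U$ whenever necessary. Hironaka's theorem gives a
  resolution as in (1) that is a finite composition of blow-ups with centres
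  over $Z$; see \cite{BM97} or \cite[Thms.~2.0.1--2.0.3]{Wlo09}. The ideal of
  the exceptional divisor of a blow-up is relatively ample. Hence there is an
  effective divisor $A$, supported in $E$, such that $\sO_Y(-A)$ is $r$-ample.
  After replacing $A$ by $kA+E$ with $k\gg0$, and then by a multiple, we have
  $\supp A=E$ and $\sO_Y(-A)$ is very ample over $U$.

  Let $f\colon Y\to B$ be the map induced by $r$. Choose sections $g_0,\dots,g_l$
  that generate the ideal $\sO_Y(-A)\subset\sO_Y$ and, together with $f$, embed
  $Y$ into $B\times\bP^l$. For $\varepsilon>0$, set
  \[
    \varphi:=\varepsilon\Bigl(|f|^2+\log\sum\nolimits_\nu|g_\nu|^2\Bigr).
  \]
  Up to the factor $\varepsilon$, the form $i\partial\bar\partial\varphi$ is the
  restriction of the sum of the Euclidean and Fubini--Study forms, so it extends
  to a K\"ahler form on $Y$. The $a_j$ are the multiplicities of $\varepsilon
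  A$, and these lie in $(0,1)$ if $\varepsilon$ is small.
\end{proof}

The third lemma is the induction step.

\begin{lem}[From degree $p+1$ to degree $p$]\label{lem:descent}
  In the setting of Lemma~\ref{lem:model}, let $f=(f_1,\dots,f_N)\colon Y\to B$
  be the map induced by $r$. Let $\alpha$ be a holomorphic $p$-form on
  $Y\setminus E$, where $p<n$. If the forms
  \[
    d\alpha,\quad df_1\wedge\alpha,\quad\dots,\quad df_N\wedge\alpha
  \]
  extend holomorphically to $Y$, then so does $\alpha$. If they are logarithmic
  along $E$, then so is $\alpha$.
\end{lem}

\begin{proof}
  Fix $y\in E$. Choose a smooth real function $\rho_0$ with compact support in
  $B$ that equals $1$ near $f(y)$, and put $\rho:=\rho_0\circ f$. Since $f$ is
  proper, $\rho$ has compact support in $Y$. Since $\varphi$ tends to $-\infty$
  along $E$, Lemma~\ref{lem:hardy} applies on $M=Y\setminus E$. The form
  \[
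    \eta=\sum_{j=1}^N\Bigl(\frac{\partial\rho_0}{\partial z_j}\circ f\Bigr)\,
    df_j\wedge\alpha+\tfrac12\rho\,d\alpha
  \]
  is a combination of the forms in the hypothesis, with coefficients that are
  smooth and compactly supported on $Y$. Let $h=y_1\cdots y_s$ be a local
  equation of $E$. By \eqref{eq:phi}, the function $e^\varphi$ is locally
  comparable to $\prod|y_j|^{2a_j}$ with $0<a_j<1$. Therefore
  \begin{equation}\label{eq:int}
    e^{-\varphi}\text{ and }e^{\varphi}|h|^{-2}\text{ are locally integrable on }Y.
  \end{equation}

  In the holomorphic case, $\eta$ is bounded. Take $\chi(t)=1+e^t$, so that
  $\chi^2/\chi'=e^{-t}+2+e^t$. The right side of \eqref{eq:hardy} is finite by
  \eqref{eq:int}. As $\chi\geq1$, the form $\alpha$ is square integrable near
  $y$, and thus holomorphic there by Remark~\ref{rem:forms}(\ref{it:L2}).

  In the logarithmic case, $h\eta$ is locally bounded. Take $\chi(t)=e^t$, so
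  that $\chi^2/\chi'=e^t$. Again the right side of \eqref{eq:hardy} is finite by
  \eqref{eq:int}, so $e^\varphi|\alpha|^2$ is integrable near $y$. As
  $|h|^2e^{-\varphi}$ is locally bounded, $h\alpha$ is square integrable near
  $y$, and thus holomorphic there. The form $h\,d\alpha$ is holomorphic by
  assumption. By Remark~\ref{rem:forms}(\ref{it:log}), $\alpha$ is logarithmic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Let $\Sigma\subset X$ be the union of the image of the $\pi$-exceptional set
  and the singular locus of $\supp D$. It contains the singular locus of $X$,
  and it has codimension at least two because $X$ is normal. Over
  $X\setminus\Sigma$, the map $\pi$ is an isomorphism that identifies $\wtilde
  D$ with $\lfloor D\rfloor$. For an open set $U\subset X$, write
  \[
    R^p(U):=H^0\bigl(U\setminus\Sigma,\,\Omega^p_X(\log\lfloor D\rfloor)\bigr).
  \]
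  The sheaf $\sF:=\pi_*\Omega^p_{\wtilde X}(\log\wtilde D)$ is coherent, torsion
  free, and locally free off $\Sigma$. We thus have inclusions
  $\sF(U)\subset\sF^{**}(U)\subset R^p(U)$, and it suffices to show that every
  $\sigma\in R^p(U)$ lies in $\sF(U)$.

  This assertion is local on $U$. We may therefore assume that $U$ carries a
  form $\tau$ as in Definition~\ref{def:lc}, and a resolution $r\colon Y\to U$ as
  in Lemma~\ref{lem:model} for $Z:=\Sigma\cup\supp D$. We first prove the
  following statement.
  \begin{itemize}
  \item[$(*)_p$] For every $\sigma\in R^p(U)$, the form $r^*\sigma$ is
    logarithmic along $E$. If $(U,D|_U)$ is klt, it is holomorphic on $Y$.
  \end{itemize}

  \smallskip\noindent\emph{Step 1: top degree.}
  Given $\sigma\in R^n(U)$, write $\sigma^{\otimes m}=u\tau$. Since $\lfloor
  D\rfloor\leq D$, the function $u$ is holomorphic on $U\setminus\Sigma$, and by
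  normality on $U$. If $h$ is a local equation of $E$, then \eqref{eq:lc} shows
  that
  \[
    (h\,r^*\sigma)^{\otimes m}=(u\circ r)\cdot h^m\,r^*\tau
  \]
  is holomorphic. So $h\,r^*\sigma$ is locally bounded, hence holomorphic. In
  the klt case the right side vanishes along $E$, and therefore so does
  $h\,r^*\sigma$. This proves $(*)_n$.

  \smallskip\noindent\emph{Step 2: descending induction.}
  Let $p<n$ and $\sigma\in R^p(U)$. If $z_1,\dots,z_N$ are the coordinates of
  $B$, then $d\sigma$ and all $dz_j\wedge\sigma$ belong to $R^{p+1}(U)$. Their
  pull-backs are $d(r^*\sigma)$ and $df_j\wedge r^*\sigma$. By
  Lemma~\ref{lem:descent}, $(*)_{p+1}$ implies $(*)_p$.

  \smallskip\noindent\emph{Step 3: passage to the given resolution.}
  The set $G:=\pi^{-1}(Z)$ is the snc divisor formed by the exceptional set of
  $\pi$ and the strict transform of $\supp D$. The bimeromorphic map
  $g:=r^{-1}\circ\pi\colon\pi^{-1}(U)\dashrightarrow Y$ is holomorphic outside an
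  analytic set of codimension at least two, and there $g^{-1}(E)=G$. By $(*)_p$
  and Remark~\ref{rem:forms}(\ref{it:log}),(\ref{it:pull}), the form
  $\pi^*\sigma=g^*r^*\sigma$ is logarithmic along $G$.

  Apply the same argument to small neighbourhoods of the points of
  $U\setminus\nklt(X,D)$. The klt case of $(*)_p$ shows that $\pi^*\sigma$ is
  holomorphic over this set. Consequently, neither $\pi^*\sigma$ nor
  $d\pi^*\sigma$ has a pole along a component of $G$ that does not belong to
  $\wtilde D$. Thus $\pi^*\sigma$ is a section of $\Omega^p_{\wtilde
  X}(\log\wtilde D)$, that is, $\sigma\in\sF(U)$.
\end{proof}

\begin{rem}[The criterion of Kebekus and Schnell]\label{rem:KS}
  The discrepancies of $(X,D)$ entered only in Step~1. Take any complex space
  $X$, let $Z$ be its singular locus, and let $r\colon Y\to U$ be as in
  Lemma~\ref{lem:model}. Given a holomorphic form $\sigma$ on $U_{\reg}$,
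  consider the span of the forms $dz_I\wedge\sigma$ and $dz_I\wedge d\sigma$, for
  all $I\subset\{1,\dots,N\}$. It is stable under $d$ and under wedge product
  with the $dz_j$. If its elements of degree $n$ extend holomorphically,
  respectively logarithmically, to $Y$, then so does $\sigma$, by
  Lemma~\ref{lem:descent} and descending induction. This is the criterion of
  \cite[Thms.~1.1 and~1.2]{KS21}.
\end{rem}

\section{Pluri-forms on rationally connected varieties}\label{sec:rc}

Together with Proposition~\ref{prop:flag} of the appendix, the extension theorem
gives a short proof of \cite[Thms.~1.3 and~3.3]{GKP14}. The use of a rational
curve at the end is the same as in that paper.

\begin{thm}[Vanishing of reflexive pluri-forms]\label{thm:rc}
  Let $X$ be a normal, factorial, rationally chain connected complex projective
  variety with canonical singularities. Then
  \[
    H^0\bigl(X,\,((\Omega^1_X)^{\otimes m})^{**}\bigr)=0
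    \quad\text{for all }m\geq1.
  \]
\end{thm}

\begin{proof}
  Suppose that there is a non-zero section, and let $n=\dim X$. Apply
  Proposition~\ref{prop:flag} to the cotangent bundle of $X_{\reg}$. We obtain
  subbundles $\sF_j$, defined outside a set of codimension at least two, and
  integers $c_j\geq0$ that are not all zero. Since $X$ is factorial, the line
  bundles $\det\sF_j\subset\Omega^j$ extend to line bundles $\sL_j$ on $X$. By
  normality, $\bigotimes_j\sL_j^{\otimes c_j}$ has a non-zero global section
  $s$.

  Let $\pi\colon\wtilde X\to X$ be a projective log resolution. A local
  generator of $\sL_j$ is a reflexive $j$-form, and $(X,0)$ is klt.
  Theorem~\ref{thm:klt} therefore yields non-zero morphisms
  $\pi^*\sL_j\to\Omega^j_{\wtilde X}$ for $1\leq j\leq n$.

  A rationally chain connected klt variety is rationally connected
  \cite[Cor.~1.5]{HM07}, so $\wtilde X$ is rationally connected. Hence a general
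  point of $\wtilde X$ lies on a curve $\gamma\colon\bP^1\to\wtilde X$ with
  $\gamma^*T_{\wtilde X}$ ample \cite[IV.3.9]{Kol96}. Choose a point at which
  neither $\pi^*s$ nor any of the above morphisms vanishes. Each
  $\gamma^*\Omega^j_{\wtilde X}$ is a sum of line bundles of negative degree, so
  $\deg\gamma^*\pi^*\sL_j<0$ for all $j$. But the section $s$ shows that
  $\sum_j c_j\deg\gamma^*\pi^*\sL_j\geq0$, a contradiction.
\end{proof}

\appendix

\section{Tensors and flags}\label{sec:app}

The proposition below is known in substance, see \cite{Bog78} and
\cite[\S1]{RR84}. We include a proof that uses only the Hilbert--Mumford
criterion, in Kempf's version for fields that need not be algebraically closed.

\begin{fact}[{Hilbert--Mumford criterion, \cite[Cor.~4.3]{Kem78}}]\label{fact:HM}
  Let $L$ be a connected reductive group over a field $K$ of characteristic
  zero, and let $v$ be a $K$-rational vector in a finite-dimensional
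  representation of $L$. If all homogeneous invariants of positive degree vanish
  at $v$, then there is a one-parameter subgroup $\mu$ of $L$, defined over $K$,
  with $\lim_{t\to0}\mu(t)v=0$.
\end{fact}

\begin{prop}[From tensors to determinants]\label{prop:flag}
  Let $\sE$ be a vector bundle of rank $n$ on a smooth complex algebraic variety
  $M$, and let $\sigma$ be a non-zero section of $\sE^{\otimes m}$, where
  $m\geq1$. After removing a closed set of codimension at least two from $M$,
  there are a full flag of subbundles $\sF_1\subset\dots\subset\sF_n=\sE$ and
  integers $c_j\geq0$, not all zero, such that
  $\bigotimes_j(\det\sF_j)^{\otimes c_j}$ has a non-zero section.
\end{prop}

\begin{proof}
  \emph{Step 1: choice of a basis.}
  Let $K=\bC(M)$, and let $e=(e_1,\dots,e_n)$ be a $K$-basis of the generic fibre
  of $\sE$. The \emph{weight} of a monomial $e_{j_1}\otimes\dots\otimes e_{j_m}$
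  is the vector $a\in\bZ^n$ that counts how often each $e_j$ occurs. Let
  $P(e)\subset\bR^n$ be the convex hull of the weights occurring in $\sigma$.
  Only finitely many polytopes arise in this way, so we can choose $e$ such that
  the Euclidean distance from $0$ to $P(e)$ is maximal. Let $w\in P(e)$ be the
  point nearest to $0$. Its entries are rational and non-negative, with sum $m$.
  Order the basis so that $w_1\geq\dots\geq w_n$. The polytope $P(e)$ lies in the
  half-space $H:=\{a\mid a\cdot w\geq|w|^2\}$.

  Group together the indices with equal $w_j$, and let $L\subset
  Q\subset\mathrm{GL}_n$ be the corresponding block diagonal and block upper
  triangular subgroups. Let $W_{\geq}$ and $W_{>}$ be the subspaces of
  $(\bC^n)^{\otimes m}$ spanned by the monomials with weight in $H$ and in the
  interior of $H$, respectively. Both are $Q$-stable, and $Q$ acts on
  $W:=W_{\geq}/W_{>}$ through its quotient $L$. The coefficients of $\sigma$
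  define a vector $x\in W\otimes K$. Choose an integer $d>0$ with
  $dw\in\bZ^n$, and let $\lambda$ be the character of $Q$ that is given on
  diagonal matrices by $\prod t_j^{dw_j}$.

  \smallskip\noindent\emph{Step 2: a semi-invariant.}
  We claim that there are a polynomial $\Phi$ on $W$ and an integer $k>0$ with
  \begin{equation}\label{eq:semi}
    \Phi(x)\neq0\quad\text{and}\quad\Phi(by)=\lambda(b)^k\,\Phi(y)
    \quad\text{for all }b\in Q,\ y\in W.
  \end{equation}
  If not, then all homogeneous $L$-invariants of positive degree on $W^{\otimes
  d}\otimes\lambda^{-1}$ vanish at $x^{\otimes d}$. Since taking invariants
  commutes with extension of the ground field, Fact~\ref{fact:HM} gives a
  one-parameter subgroup of $L$ over $K$ that drives $x^{\otimes d}$ to zero.
  After changing $e$ by an element of $L(K)$ to a basis $e'$, this subgroup is
  diagonal, with exponents $u\in\bZ^n$. Every weight $a$ that occurs in $x$ in
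  the new basis then satisfies $(a-w)\cdot u>0$. Now $P(e')\subset H$, and
  $P(e')\cap\partial H$ is the convex hull of these weights. Hence $w\notin
  P(e')$. As $w$ is the unique point of $H$ nearest to $0$, the distance from $0$
  to $P(e')$ exceeds $|w|$. This contradicts the choice of $e$.

  \smallskip\noindent\emph{Step 3: the section.}
  Outside a set of codimension at least two, the subspaces $\langle
  e_1,\dots,e_j\rangle$ extend to a flag of subbundles $\sF_j$. A local frame
  $s=(s_1,\dots,s_n)$ adapted to this flag differs from $e$ by an upper
  triangular matrix over $K$. The coefficients of $\sigma$ in the frame $s$
  therefore take values in $W_{\geq}$, and define a regular $W$-valued function
  $x_s$. Put $w_{n+1}:=0$ and $c_j:=kd(w_j-w_{j+1})\geq0$, and consider
  \[
    \Phi(x_s)\cdot\bigotimes_{j=1}^n(s_1\wedge\dots\wedge s_j)^{\otimes c_j}.
  \]
  Replacing $s$ by $sb$, with $b$ upper triangular, multiplies the first factor
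  by $\lambda(b)^{-k}$ and the second by $\lambda(b)^k$. These local sections
  thus glue, and the result is non-zero by \eqref{eq:semi}. Finally,
  $\sum_j c_j=kdw_1>0$.
\end{proof}

\end{document}
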